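\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\def\nd{\noindent}
\def\mk{\medskip}
\def\lr#1{\langle #1\rangle}
\def\bz{\beta}
\def\az{\alpha}
\def\fq{{\mathbb F}_q}
\def\ql{\overline{\mathbb Q}_\ell}
\def\bB{{\bf B}}
\def\cc{{\mathcal C}}
\def\cs{{\mathcal S}}
\def\cv{{\mathcal V}}
\def\cn{{\mathcal N}}
\def\cp{{\mathcal P}}
\def\ck{{\mathcal K}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Aut{\operatorname{Aut}}
\def\Iso{\operatorname{Iso}}
\def\Av{\operatorname{Av}}
\def\Gr{\operatorname{Gr}}
\def\tr{\operatorname{tr}}
\def\udim{\operatorname{\underline{dim}}}
\def\qb#1#2{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\def\eop{\hfill$\square$}

\title[Wild quivers and canonical bases]{Representations of wild quivers and the local systems of canonical bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a tame quiver, the local systems underlying the canonical basis
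come from symmetric groups. We find what replaces them for an
arbitrary quiver without oriented cycles. Fix a sincere dimension
vector $\bz$ and let $n$ be large. The canonical basis elements of
degree $n\bz$ which have full support and are detected by
subrepresentations of bounded dimension are labelled by smaller
canonical basis elements, semistable for the Euler form $\lr{-,\bz}$.
A stable element is a label exactly when its support has moduli. If
it has at least two moduli, the corresponding monodromy group is
symplectic or orthogonal, and its rank tends to infinity with $n$.
Such groups occur along every Schur root of negative norm. Hence a
quiver is wild if and only if its canonical basis contains a sheaf
with infinite monodromy. Finally, for any fixed wild quiver, the
direct image of the constant sheaf under any projective morphism to
an affine variety is, up to shift, the restriction of a single
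canonical basis sheaf.
\end{abstract}

\maketitle

\bigskip
\centerline{\bf 0. Introduction}
\bigskip

\nd{\bf 0.1} Let $Q$ be a quiver without oriented cycles and $\bB$
the canonical basis of the corresponding quantized enveloping algebra
$U^+$. In Lusztig's construction [L2], an element of $\bB$ is a simple
perverse sheaf on a variety of representations of $Q$. It is
therefore given by a support and an irreducible local system. For a
Dynkin quiver the supports are the orbit closures and the local
systems are trivial [L1]. For a tame quiver both were determined by
Lusztig [L3] and by Li and Lin [LL]. The local systems are then
irreducible representations of symmetric groups. Lin, Xiao and Zhang
[LXZ] recovered the affine canonical basis inside the Ringel-Hall
algebra. There the symmetric groups appear through Schur functions,
after an orthogonalization of the imaginary root vectors. More
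recently, Wu and Xiao [WX] have studied the Frobenius weights and the
pointwise purity of these sheaves. All these works depend on the list
of indecomposable representations. For a wild quiver there is no such
list.

\mk\nd{\bf 0.2} The purpose of this paper is to find out what the
local systems and the stalks become in the wild case. Fix a sincere
dimension vector $\bz$, and let $y$ be a general representation of
dimension $n\bz$. For $c\in\bB$ of degree $e$, consider the
cohomology of the quiver Grassmannian $\Gr_e(y)$ with coefficients in
$c$. As $y$ varies, this is a sum of local systems of canonical basis
elements of degree $n\bz$. We keep $e$ bounded and take $n$ large.

We show that this cohomology has at most one constituent $\cv_c$ not
already found for a smaller $e$. The nonzero $\cv_c$ are pairwise
distinct, and they arise only when $c$ is semistable for
$\lr{-,\bz}$ (Theorem~3.2). If $c$ is stable and its support has $D$
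moduli, then $\cv_c\neq0$ exactly when $D\geq1$. For $D\geq2$ the
monodromy group of $\cv_c$ is $Sp$, $SO$ or $O$, and different $c$
give independent groups (Theorem~4.2). For the Kronecker quiver the
$\cv_c$ are the Specht modules with a long first row. Along every
Schur root of negative norm, on the other hand, we obtain arbitrarily
many classical groups of arbitrarily large rank (Theorem~5.2). Thus
the monodromy of $\bB$ detects the representation type of $Q$.

The stalks at special representations admit no such description. If
$Q$ is wild, the cohomology of every projective variety is a stalk of
a canonical basis sheaf, and the same holds in families
(Theorem~6.3).

We do not classify all of $\bB$. Sections~3--5 concern elements with
full support, in the range where $e$ is small compared with $n$. For
$c$ semistable but not stable, we do not decide in general whether
$\cv_c$ vanishes.

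\mk\nd{\bf 0.3} Some signs of these phenomena were known. Derksen,
Weyman and Zelevinsky [DWZ] observed that a Grassmannian of a general
representation can be a curve of genus three. Reineke [Re] proved
that every projective variety is a quiver Grassmannian. Hille [H]
used generalized Kronecker quivers for this, and Ringel [Ri] showed
that any wild quiver suffices. Section~6 builds on their idea. What
it adds is a small map, as in Lusztig's work on tight monomials [L4],
which makes the whole cohomology belong to one basis element.

The method of finding a monodromy group from the moments of a trace
function is due to Larsen and Katz [Kz2], and we use a theorem of
Guralnick and Tiep [GT] to conclude. Our averages are modelled on the
statistics of random matrices over finite fields, as in [FW]. The
point specific to quivers is a factorization in the Ringel-Hall
algebra (Lemma~2.4). It orthogonalizes the relevant functions without
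any classification of representations, and plays for us the role of
the orthogonalization in [LXZ, \S9].

\mk\nd{\bf 0.4} Section~1 collects what we need on Lusztig's sheaves
and their trace functions. In Section~2 we count homomorphisms from
small representations into a large one. Section~3 constructs the
local systems $\cv_c$, and Section~4 computes their monodromy groups.
In Section~5 we apply this to Schur roots. Section~6, on stalks, is
independent of Sections~2--4.

\bigskip
\centerline{\bf 1. Lusztig's sheaves and Ringel-Hall algebras}
\bigskip

\nd{\bf 1.1} Let $Q=(I,H,s,t)$ be a finite quiver without oriented
cycles. We work over $k=\overline{\mathbb F}_p$ with $\ql$-sheaves,
and identify $\ql$ with $\mathbb C$. The Euler form is
$$\lr{u,\nu}=\sum_{i\in I}u_i\nu_i-\sum_{h\in H}u_{s(h)}\nu_{t(h)}.$$
Dimension vectors are ordered componentwise. Let $E_\nu$ be the space
of representations of dimension $\nu$, with the action of
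$G_\nu=\prod_i GL_{\nu_i}$.

We write $\bB_\nu$ for the canonical basis in degree $\nu$. For
$b\in\bB_\nu$, put $|b|=\nu$ and let $L_b$ be the corresponding simple
perverse sheaf on $E_\nu$, with support $\Sigma_b$. By [L2], the $L_b$
are $G_\nu$-equivariant and self-dual, and direct sums of their
shifts are preserved by induction and restriction. Since $Q$ has no
oriented cycles, $\ql[\dim E_\nu]$ is one of the $L_b$.

We say that $b$ has {\it full support} if $\Sigma_b=E_\nu$. On a dense
open subset of $\Sigma_b$, the sheaf $L_b$ is a shift of an
irreducible self-dual local system. Put $\varepsilon(b)=1$ if this
local system is orthogonal, and $\varepsilon(b)=-1$ if it is
symplectic. The {\it monodromy group} of a local system is the
Zariski closure of the image of the geometric fundamental group.

\mk\nd{\bf 1.2} For $e\leq\nu$, let $\widetilde E$ be the variety of
pairs $(y,A)$, where $y\in E_\nu$ and $A\subseteq y$ is a
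subrepresentation of dimension $e$. It is smooth and irreducible, and
$$\dim\widetilde E=\dim E_\nu+\lr{e,\nu-e}.$$
The projection $\pi:\widetilde E\to E_\nu$ is proper with fibres
$\Gr_e(y)$. For $c\in\bB_e$, let $\widetilde L_c$ be the pullback of
$L_c$ under $(y,A)\mapsto A$, shifted so as to be perverse, and put
$$K_c=R\pi_*\widetilde L_c.$$
This is the induction of a constant sheaf and $L_c$. So it is a
self-dual direct sum of shifts of sheaves $L_b$ with $b\in\bB_\nu$.

Let $b\in\bB_\nu$ have full support. We say that $b$ {\it occurs in}
$K_c$ if a shift of $L_b$ is a summand of $K_c$. We call $b$ {\it old
for} $c$ if it occurs in some $K_{c'}$ with $|c'|<|c|$, and {\it new
for} $c$ if it occurs in $K_c$ and is not old.

\mk\nd{\bf 1.3} For functions on the isomorphism classes of
representations over $\fq$, put
$$(f*g)(A)=\sum_{K\subseteq A}f(A/K)g(K),\qquad
\{f,g\}=\sum_{[A]}\frac{f(A)g(A)}{|\Aut A|}.$$
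The pairing is used when one of the functions has finite support. A
function with value $1$ at the zero representation is invertible for
$*$. Let $\cc=\bigoplus_e\cc_e$ be the composition algebra, generated
by the characteristic functions of the simple representations.

Only finitely many sheaves occur in any argument below. We define
them over a finite field, pure of weight zero, and let $\fq$ be an
extension of that field. By self-duality we can arrange that the
Frobenius trace of $L_c$ is real on a dense open subset of
$\Sigma_c$. For $c\in\bB_e$ put
$$t_c=q^{\dim G_e/2}\,\tr_{L_c}.$$
These functions span $\cc_e$ (see [L5]).

\mk\nd{\bf Lemma 1.1} {\sl Let $f\in\cc_e$, and let $g,g'$ be
arbitrary functions with $g(0)=g'(0)=1$. There are $f_u\in\cc_u$, for
$u<e$, such that for every function $\psi$
$$\{f,g*\psi*g'\}=\{f,\psi\}+\sum_{u<e}\{f_u,\psi\}.$$}

\nd{\bf Proof.} Up to scalars depending only on degrees, the adjoint
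of $*$ is Green's comultiplication, which maps $\cc$ to
$\cc\otimes\cc$ by [G]. Apply it twice to $f$, and pair the two outer
factors with $g$ and $g'$. \eop

\mk\nd{\bf 1.4} All limits will be taken as $q\to\infty$, with the
sheaves fixed. Given finitely many Frobenius eigenvalues $\lambda$,
we can choose the sequence of extensions so that the corresponding
powers of every $\lambda/|\lambda|$ tend to $1$. We always do this
for the eigenvalues in use. We need two standard consequences of
Deligne's theorem on weights [De]; see [Kz2, Chapter~1].

\mk\nd{\bf Lemma 1.2} {\sl {\rm(1)} We have
$\{t_c,\overline{t_{c'}}\}\to\delta_{cc'}$. This remains true if the
sum is restricted to an invariant open subset which meets $\Sigma_c$.

{\rm(2)} For a local system pure of weight zero on a smooth
irreducible variety, the average of its trace function tends to the
dimension of its space of geometric invariants.} \eop

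\bigskip
\centerline{\bf 2. Homomorphisms into a large representation}
\bigskip

\nd{\bf 2.1} For a linear form $\sigma$ on $\mathbb ZI$, write
$\sigma(A)=\sigma(\udim A)$. We call $A$ {\it $\sigma$-semistable} if
$\sigma(A)=0$ and $\sigma(K)\geq0$ for all $K\subseteq A$. We call it
{\it $\sigma$-stable} if moreover $A\neq0$ and $\sigma(K)>0$ for all
proper nonzero subrepresentations over $k$.

In Sections~2--4 we fix dimension vectors $\bz$ and $e_0$, with all
$\bz_i>0$, and put
$$\nu=n\bz,\qquad\theta=\lr{-,\bz}.$$
Stability refers to $\theta$. The semistable representations form an
abelian subcategory $\cs$, closed under extensions.

\mk\nd{\bf Convention.} {\sl The letter $y$ denotes a point of
$E_\nu$, and $\Av$ is the average over $E_\nu(\fq)$. The other
representations which we map into $y$ have dimension bounded
independently of $n$. The letter $C$ denotes constants depending only
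on $Q$ and this bound. The phrase ``$n$ is large'' never involves $p$
or $q$.}

\mk Let $h_y(A)$ be the number of homomorphisms $A\to y$, and
$i_y(A)$ the number of injective ones. Thus $h_y=i_y*{\bf1}$, where
${\bf1}$ is the constant function.

\mk\nd{\bf Lemma 2.1} {\sl Let $\ck$ be a set of subrepresentations
of $A$. The average number of homomorphisms $A\to y$ with kernel in
$\ck$ is
$$\sum_{K\in\ck}q^{n\theta(A/K)}\bigl(1+O(q^{C-n})\bigr).$$
If $A\in\cs$, this equals $|\ck\cap\cs|+O(q^{C-n})$.}

\mk\nd{\bf Proof.} Let $B$ have dimension $u$. There are
$\prod_i\prod_{0\leq j<u_i}(q^{\nu_i}-q^j)$ injective graded linear
maps from $B$ to the underlying space of $y$. The condition that a
given one be a homomorphism consists of
$\sum_hu_{s(h)}\nu_{t(h)}$ independent affine equations on $y$. Hence
$$\Av\, i_y(B)=q^{n\theta(u)}\prod_i\prod_{0\leq j<u_i}(1-q^{j-\nu_i}).$$
Take $B=A/K$ and sum over $K$. If $A\in\cs$, then $\theta(A/K)\leq0$,
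with equality exactly when $K\in\cs$. Since $A$ has at most $q^C$
subrepresentations, the second assertion follows. \eop

\mk Let $\cn$ be the class of representations all of whose nonzero
quotients have $\theta<0$. Let $\cp$ be the class of those all of
whose nonzero subrepresentations have $\theta>0$. By the
Harder-Narasimhan filtration, every $A$ has a unique filtration
$$A'\subseteq A''\subseteq A,\qquad
A'\in\cn,\quad A''/A'\in\cs,\quad A/A''\in\cp.\eqno(2.1)$$

\mk\nd{\bf Lemma 2.2} {\sl For large $n$ there is a dense open set
$U\subseteq E_\nu$ such that the following hold for all $y\in U$ and
all $A$ with $\udim A\leq e_0$.

{\rm(1)} If $A$ embeds in $y$, then $\theta(A)\geq0$.

{\rm(2)} If $A\in\cp$, then $\Ext^1(A,y)=0$.}

\mk\nd{\bf Proof.} If $\theta(A)<0$, then $\Av\,i_y(A)=O(q^{C-n})$. If
$A\in\cp$, then
$$\Av\,|\Ext^1(A,y)|=q^{-n\theta(A)}\Av\,h_y(A)
=\sum_{K\subseteq A}q^{-n\theta(K)}\bigl(1+O(q^{C-n})\bigr)=1+O(q^{C-n}).$$
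So, for each $u\leq e_0$, the constructible set of pairs
$(A,y)\in E_u\times E_\nu$ violating (1) or (2) has
$O(q^{\dim E_\nu+C-n})$ points over $\fq$, for every $q$. For $n>C$
its dimension is less than $\dim E_\nu$, so it does not dominate
$E_\nu$. \eop

\mk\nd{\bf 2.2} Define a function $\psi_y$, vanishing outside $\cs$,
by the recursion
$$i_y(A)=\sum_{K\subseteq A,\ K\in\cs}\psi_y(K)\qquad(A\in\cs).$$
Writing $1_\cs$ for the characteristic function of $\cs$, this says
that $1_\cs\cdot i_y=1_\cs*\psi_y$. For stable $A$ we have
$\psi_y(A)=i_y(A)-1$.

\mk\nd{\bf Lemma 2.3} {\sl For $A,A'\in\cs$ we have
$$\Av\bigl(\psi_y(A)\psi_y(A')\bigr)=|\Iso(A,A')|+O(q^{C-n}).$$}

\nd{\bf Proof.} A pair of injections is a homomorphism
$A\oplus A'\to y$ whose kernel meets both summands in zero. Such a
kernel lies in $\cs$ exactly when it is the graph of an isomorphism
between semistable subrepresentations $K\subseteq A$ and
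$K'\subseteq A'$. By Lemma~2.1,
$$\Av\bigl(i_y(A)i_y(A')\bigr)=\sum_{K,K'}|\Iso(K,K')|+O(q^{C-n}).$$
Now apply M\"obius inversion in each variable. Its coefficients are
$O(q^C)$. \eop

\mk\nd{\bf Lemma 2.4} {\sl For large $n$ there are functions $g,g'$,
independent of $y$ and with $g(0)=g'(0)=1$, such that
$$i_y=g*\psi_y*g'$$
in degrees at most $e_0$, for all $y\in U(\fq)$.}

\mk\nd{\bf Proof.} Consider the filtration (2.1). Lemma~2.2 gives
$\Hom(A',y)=0$ and $\Ext^1(A/A'',y)=0$. Therefore
$$h_y(A)=q^{n\theta(A/A'')}\,h_y(A''/A').$$
This means that $h_y=w*(1_\cs\cdot h_y)*1_\cn$, where
$w=q^{n\theta}1_\cp$.

The image in $y$ of a semistable representation has $\theta\leq0$,
and so $\theta=0$ by Lemma~2.2(1). Hence both the image and the
kernel are semistable, and
$$1_\cs\cdot h_y=(1_\cs\cdot i_y)*1_\cs=1_\cs*\psi_y*1_\cs.$$
We may take $g=w*1_\cs$ and $g'=1_\cs*1_\cn*{\bf1}^{-1}$. \eop

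\mk\nd{\bf 2.3} For stable $A$, let $z_A(y)$ be $1$ if $\Hom(A,y)=0$
and $0$ otherwise. Put
$$\eta=\prod_{j\geq1}(1-q^{-j})=1-q^{-1}+O(q^{-2}).$$
The next lemma says that the $z_A$ are almost independent.

\mk\nd{\bf Lemma 2.5} {\sl Fix $r$ and $R$, and let $n$ be large. If
$A_0,\dots,A_r$ are pairwise non-isomorphic stable representations of
dimension at most $e_0$, then
$$\Av(z_{A_1}\cdots z_{A_r})=\eta^r+O(q^{-R}),\qquad
\Av\bigl(i_y(A_0)z_{A_1}\cdots z_{A_r}\bigr)=\eta^r+O(q^{-R}).$$}

\nd{\bf Proof.} Put $d_j=\dim\Hom(A_j,y)$, and let $\qb ds$ be the
number of $s$-dimensional subspaces of $\fq^d$. Suppose we choose,
for each $j$, a linearly independent $s_j$-tuple in $\Hom(A_j,y)$.
This is the same as choosing a map $\bigoplus_jA_j^{s_j}\to y$ whose
kernel contains no nonzero object of $\cs$. By Lemma~2.1, for all
$s_j\leq R+1$,
$$\Av\prod_{j=0}^r\qb{d_j}{s_j}
=\prod_{j=0}^r|GL_{s_j}(\fq)|^{-1}+O(q^{C-n}).\eqno(2.2)$$

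Let $T(d)=\sum_{s=0}^R(-1)^sq^{\binom s2}\qb ds$. Then $T(0)=1$, and
$T(d)=(-1)^Rq^{\binom{R+1}2}\qb{d-1}R$ for $d\geq1$. So
$$|z_{A_j}-T(d_j)|\leq\rho_j,\qquad\text{where}\quad
\rho_j=q^{\binom{R+1}2}\qb{d_j}{R+1}.$$
It follows that $\prod_{j\geq1}z_{A_j}$ and $\prod_{j\geq1}T(d_j)$
differ by at most $\prod_{j\geq1}(1+\rho_j)-1$. By (2.2) the average
of this bound is $O(q^{-R})$. Again by (2.2), together with Euler's
identity
$$\sum_{s\geq0}(-1)^sq^{\binom s2}|GL_s(\fq)|^{-1}=\eta,$$
the average of $\prod_{j\geq1}T(d_j)$ is $\eta^r+O(q^{-R})$. This
proves the first formula.

The same estimates hold after inserting the factor
$h_y(A_0)-1=(q-1)\qb{d_0}1$. This factor exceeds $i_y(A_0)$ by a
non-negative function of average $O(q^{C-n})$, by Lemma~2.1. The
second formula follows. \eop

\bigskip
\centerline{\bf 3. The local systems arising from semistable representations}
\bigskip

\nd{\bf 3.1} We call $c\in\bB$ {\it semistable} (resp. {\it stable})
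if $\Sigma_c$ contains a semistable (resp. stable) representation.
For $|c|\leq e_0$ define two functions on $E_\nu(\fq)$:
$$R_c(y)=\{t_c,i_y\}=\sum_{A\subseteq y}t_c(A),\qquad
P_c(y)=\{t_c,\psi_y\}.$$
Clearly $P_c=0$ unless $c$ is semistable. Write $(f,g)=\Av(f\bar g)$
and $\|f\|^2=(f,f)$.

\mk\nd{\bf Lemma 3.1} {\sl Let $n$ be large.

{\rm(1)} If $c$ and $c'$ are semistable, then
$(P_c,P_{c'})\to\delta_{cc'}$.

{\rm(2)} On $U(\fq)$, the function $P_c-R_c$ is a linear combination
of the $R_{c'}$ with $|c'|<|c|$.}

\mk\nd{\bf Proof.} By Lemma~2.3,
$(P_c,P_{c'})=\{1_\cs\cdot t_c,\overline{t_{c'}}\}+O(q^{C-n})$. So (1)
follows from Lemma~1.2(1). By Lemmas~2.4 and~1.1, the function
$R_c-P_c$ is, on $U(\fq)$, a combination of the $P_{c'}$ with
$|c'|<|c|$. Induction on $|c|$ gives (2). \eop

\mk\nd{\bf 3.2} Shrink $U$ so that each $L_b$, $b\in\bB_\nu$, is on
$U$ either zero or a shifted local system. If $b$ has full support,
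let $\chi_b$ be the trace function of this local system, normalized
to weight zero and extended by zero outside $U$. By Lemma~1.2(2),
$(\chi_b,\chi_{b'})\to\delta_{bb'}$. Hence
$$\Bigl\|\sum_ba_b\chi_b\Bigr\|^2=(1+o(1))\sum_b|a_b|^2,\eqno(3.1)$$
uniformly in the coefficients $a_b$, which may depend on $q$.

Let $c\in\bB_e$, and normalize $\widetilde L_c$ to weight zero. Let
$M^j_{c,b}$ be the multiplicity space of $L_b$ in ${}^pH^j(K_c)$. It
is pure of weight $j$ by [BBD], and $\dim M^j_{c,b}=\dim
M^{-j}_{c,b}$ by self-duality. We have
$$\dim\widetilde E-\dim E_e=\dim E_\nu+n\theta(e)-\dim G_e.\eqno(3.2)$$
So the trace formula gives, on $U(\fq)$,
$$R_c=\pm q^{n\theta(e)/2}\sum_bm_{c,b}\chi_b,\qquad
m_{c,b}=\sum_j(-1)^j\tr(\mathrm{Fr},M^j_{c,b}).$$
Suppose that $b$ occurs in $K_c$, and let $j$ be maximal with
$M^j_{c,b}\neq0$. Then $j\geq0$, and by the convention of~1.4
$$m_{c,b}\sim(-1)^jq^{j/2}\dim M^j_{c,b}.\eqno(3.3)$$

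\mk\nd{\bf Theorem 3.2} {\sl For all large $n$, the following hold
for every $c\in\bB$ with $|c|\leq e_0$.

{\rm(1)} At most one $b\in\bB_{n\bz}$ is new for $c$. If there is
one, then $c$ is semistable, and $L_b$ appears in $K_c$ exactly once,
without shift.

Let $\cv_c$ be the local system of this $b$, and put $\cv_c=0$ if
there is none.

{\rm(2)} The nonzero $\cv_c$ are pairwise non-isomorphic. They are
exactly the local systems of the elements with full support which
occur in some $K_{c'}$ with $|c'|\leq e_0$.}

\mk\nd{\bf Proof.} By Lemma~3.1(2), there are coefficients $a_b$ with
$$1_UP_c=\pm q^{n\theta(e)/2}\sum_{b\text{ new}}m_{c,b}\chi_b
+\sum_{b\text{ old}}a_b\chi_b.\eqno(3.4)$$
If $c$ is not semistable, the left side is zero. Then (3.1) and (3.3)
show that there is no new $b$.

If $c$ is semistable, then $\theta(e)=0$ and $\|P_c\|\to1$. By (3.1),
$$\sum_{b\text{ new}}|m_{c,b}|^2+\sum_{b\text{ old}}|a_b|^2
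+\|P_c-1_UP_c\|^2\longrightarrow1.$$
By (3.3) there is at most one new $b$, and its total multiplicity
space is one-dimensional and lies in degree zero. This proves (1). If
such a $b$ exists, the other two terms tend to zero. So, for a
suitable sign,
$$\|P_c\mp\chi_b\|\to0.\eqno(3.5)$$
If $b$ were also new for some $c'\neq c$, we would get
$|(P_c,P_{c'})|\to1$, contrary to Lemma~3.1(1). Finally, if $b$
occurs in $K_{c'}$ with $|c'|$ minimal, then $b$ is new for $c'$.
\eop

\mk\nd{\bf Lemma 3.3} {\sl If $\cv_c=0$, then $\|1_UP_c\|\to0$.}

\mk\nd{\bf Proof.} Each old $b$ in (3.4) is new for some $c'\neq c$.
By (3.5) and Lemma~3.1(1), $(P_c,\chi_b)\to0$. The $a_b$ are bounded
and the $\chi_b$ are orthonormal in the limit, so all $a_b\to0$. \eop

\mk\nd{\bf 3.3} Here are two examples, with $p$ large. Let $Q$ have
$m$ arrows $1\to2$, and let $\bz=(1,1)$.

If $m=2$, a general $y$ is a sum of $n$ simple regular modules, and
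$\Gr_{l\bz}(y)$ is the set of $l$-element subsets of these. The
semistable $c$ of degree $l\bz$ correspond to the partitions $\mu$ of
$l$ by [L3]. Pieri's rule shows that $\cv_c$ is the Specht module of
the partition $(n-l,\mu)$.

If $m=3$, take $e=(1,2)$ and let $c$ be the constant sheaf. Then
$\Gr_e(y)$ is the plane curve $\det(x_1y_1+x_2y_2+x_3y_3)=0$, and
$\cv_c$ is its first cohomology, of rank $(n-1)(n-2)$.

\bigskip
\centerline{\bf 4. The monodromy groups}
\bigskip

\nd{\bf 4.1} Let $c\in\bB_e$ be stable, with $e\leq e_0$. The {\it
number of moduli} of $c$ is
$$D(c)=\dim\Sigma_c-\dim G_e+1.$$
This is the dimension of the image of $\Sigma_c$ in the moduli space
of stable representations. For the constant sheaf it is $1-\lr{e,e}$.

Choose an invariant dense open subset of $\Sigma_c$ which consists of
stable representations, and on which $L_c$ is a shifted local system
with real trace. Let $t^\circ_c$ be $t_c$ on this subset and zero
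elsewhere. A stable representation has $q-1$ automorphisms. So purity
and Lemma~1.2(1) give
$$t_c^\circ(A)=O\bigl(q^{(1-D(c))/2}\bigr),\qquad
\frac1{q-1}\sum_{[A]}t^\circ_c(A)t^\circ_{c'}(A)\to\delta_{cc'}.\eqno(4.1)$$
Define
$$W_c=\sum_{[A]}t_c^\circ(A)\,(\eta-z_A).$$

\mk\nd{\bf Lemma 4.1} {\sl Fix $r\geq4$ and let $n$ be large.

{\rm(1)} If $D(c)\geq1$, the moments of $W_c$ of order at most $r$
are bounded.

{\rm(2)} The joint moments of order at most $r$ of the $W_c$ with
$D(c)\geq2$ tend to those of independent standard Gaussian variables.

{\rm(3)} For every stable $c$ we have $\|P_c-W_c\|\to0$.}

\mk\nd{\bf Proof.} Since $z_A^2=z_A$, a joint moment of order at most
$r$ is a combination of $O(q^C)$ averages of square-free monomials in
the $z_A$, with coefficients $O(q^C)$. Take $R$ large in Lemma~2.5.
Up to an error $o(1)$, we may then compute as if the $z_A$ were
independent Bernoulli variables with mean $\eta$.

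For independent variables, the joint cumulant of
$W_{c_1},\dots,W_{c_s}$ is
$$\kappa_s\sum_{[A]}t^\circ_{c_1}(A)\cdots t^\circ_{c_s}(A),$$
where $\kappa_s$ is the $s$-th cumulant of $\eta-z_A$. We have
$\kappa_1=0$, $\kappa_2=\eta(1-\eta)\sim q^{-1}$, and
$\kappa_s=O(q^{-1})$. By (4.1), the joint cumulant tends to
$\delta_{c_1c_2}$ if $s=2$. If $s\geq3$, then (4.1) and the
Cauchy-Schwarz inequality bound it by
$O(\prod_{j\geq3}q^{(1-D(c_j))/2})$. This proves (1) and (2). It also
shows that $\|W_c\|\to1$ for every stable $c$.

For (3), put
$$P^\circ_c=\{t_c^\circ,\psi_y\}
=\frac1{q-1}\sum_{[A]}t^\circ_c(A)\,(i_y(A)-1).$$
Lemmas~2.3 and~1.2(1) give $\|P_c-P_c^\circ\|\to0$. By Lemma~2.5 and
the identity $z_A\,i_y(A)=0$,
$$\Av\bigl((\eta-z_A)(i_y(A')-1)\bigr)=\eta\,\delta_{[A],[A']}+O(q^{-R}).$$
Hence $(W_c,P^\circ_c)\to1$. Since both norms tend to $1$, (3)
follows. \eop

\mk\nd{\bf 4.2} We need two facts about algebraic groups. Let $V$
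have dimension at least $9$, and let $\mathcal G$ be $O(V)$ or
$Sp(V)$. Then $\dim(V^{\otimes8})^{\mathcal G}=105$.

(a) Let $G\subseteq\mathcal G$ be a closed subgroup with reductive
identity component. If $\dim(V^{\otimes8})^G=105$, then
$G\supseteq[\mathcal G,\mathcal G]$ ([GT, Theorem~1.4]).

(b) Let a reductive group $G$ act faithfully on
$V_1\oplus\dots\oplus V_s$. Suppose that each $\dim V_j\geq9$, and
that the image of $G$ in $GL(V_j)$ is $Sp(V_j)$, $SO(V_j)$ or
$O(V_j)$. If no two of the $V_j$ differ by a character, then
$G^\circ$ is the product of the identity components of these images
(the Goursat-Kolchin-Ribet criterion, [Kz1, 1.8]).

\mk\nd{\bf Theorem 4.2} {\sl Fix $N$. For all large $n$, the
following hold for the stable $c\in\bB$ with $|c|\leq e_0$.

{\rm(1)} $\cv_c\neq0$ if and only if $D(c)\geq1$.

{\rm(2)} If $D(c)\geq2$, then $\cv_c$ has rank at least $N$. Its
monodromy group is the full symplectic group if
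$(-1)^{D(c)-1}\varepsilon(c)=-1$. Otherwise it is the full orthogonal
or special orthogonal group.

{\rm(3)} The identity component of the monodromy group of
$\bigoplus_{D(c)\geq2}\cv_c$ is the product of the identity
components of the groups in {\rm(2)}.}

\mk\nd{\bf Proof.} We may assume $N\geq9$. Choose $m\geq4$ with
$(2m-1)!!\geq N^{2m}$, and take $r=2m+2$ in Lemma~4.1.

(1) Suppose $D(c)\geq1$. The complement of $U$ has measure
$O(q^{-1})$, and $\Av(W_c^4)$ is bounded. By the Cauchy-Schwarz
inequality, $\|W_c-1_UW_c\|\to0$. Thus $\|1_UP_c\|\to1$, and
$\cv_c\neq0$ by Lemma~3.3.

Suppose $D(c)=0$. Then $t_c^\circ$ is supported on a single class
$[A]$. The open set $U'$ on which $\Hom(A,y)=0$ is nonempty by
Lemma~2.5. On it we have $W_c=t^\circ_c(A)(\eta-1)=O(q^{-1/2})$. So
$\|1_{U'}P_c\|\to0$, which is incompatible with (3.5). Hence
$\cv_c=0$.

(2) Write $\chi$ for the trace function of $\cv_c$, write $V$ for its
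fibre, and let $G$ be its monodromy group. By (3.5) and Lemma~4.1(3),
$W_c\mp\chi$ tends to zero in $L^2$. It is bounded in $L^{2m+2}$,
since $|\chi|\leq\dim V$. So it tends to zero in $L^{2m}$. Now
Lemmas~1.2(2) and~4.1(2) give
$$\dim(V^{\otimes2j})^G=\lim\Av(\chi^{2j})=(2j-1)!!\qquad(j\leq m).$$
The case $j=m$ shows that $\dim V\geq N$. The representation $V$ is
irreducible and self-dual, so $G^\circ$ is reductive and $G$ lies in
$O(V)$ or $Sp(V)$. The case $j=4$ and fact (a) show that $G$ contains
$SO(V)$ or equals $Sp(V)$.

It remains to find the sign. A form of sign $\varepsilon$ on a local
system over a $d$-dimensional variety gives a self-duality of sign
$(-1)^d\varepsilon$ on its intersection complex. This sign is
preserved by proper direct image, and it is inherited by a self-dual
summand of multiplicity one. By (3.2), the support of
$\widetilde L_c$ has dimension $\dim E_\nu+D(c)-1$. So $\cv_c$ has
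sign $(-1)^{D(c)-1}\varepsilon(c)$.

(3) Let $\chi,\chi'$ belong to two different elements $c,c'$. As in
(2), we find $\Av(\chi^2\chi'^2)\to1$. If the two local systems
differed by a character, their endomorphism sheaves would be
isomorphic, and this limit would be $3$. So fact (b) applies. \eop

\mk\nd{\bf Remark.} The bounds on $n$ do not depend on $p$. For fixed
$n$, the complexes $K_c$ and their decompositions can be spread out
from characteristic zero ([BBD, \S6]). The dimensions of invariants
used above are top Betti numbers with compact support, so they are
the same over $\mathbb C$ as in large characteristic. Hence
Theorems~3.2 and~4.2 also hold over $\mathbb C$.

\bigskip
\centerline{\bf 5. Local systems along a Schur root}
\bigskip

\nd{\bf 5.1} A dimension vector is called $\sigma$-stable (resp.
$\sigma$-semistable) if its general representation is so. These
properties do not depend on the characteristic, by [CB]. Over
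$\mathbb C$, let $SI(\gamma,\sigma)$ be the space of semi-invariants
on $E_\gamma$ of weight $\sigma$. The sign is chosen so that
$\operatorname{Proj}\bigoplus_lSI(\gamma,l\sigma)$ is the moduli space
of $\sigma$-semistable representations [Ki]. This space has dimension
$1-\lr{\gamma,\gamma}$ if $\gamma$ is $\sigma$-stable. We use the
following results.

(a) A Schur root $\bz$ is stable for
$\sigma_\bz=\lr{-,\bz}-\lr{\bz,-}$ ([S]).

(b) If $\gamma$ is $\sigma$-stable and $\lr{\gamma,\gamma}<0$, then
every positive multiple of $\gamma$ is $\sigma$-stable ([DW2]).

(c) $\dim SI(\az,\lr{-,\gamma})=\dim SI(\gamma,-\lr{\az,-})$ for all
dimension vectors $\az,\gamma$ ([DW1]).

(d) Let $\az$ be $\sigma$-semistable. Suppose that the stable factors
of its general representation have the distinct dimension vectors
$e_1,\dots,e_s$, with multiplicities $a_1,\dots,a_s$. Then
$SI(\az,n\sigma)\cong\bigotimes_jS^{a_j}SI(e_j,n\sigma)$. If all
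$\lr{e_j,e_j}\geq0$, then the corresponding data for $l\az$ are the
same $e_j$ with multiplicities $la_j$ ([DW2, \S3]).

\mk\nd{\bf Lemma 5.1} {\sl Let $\bz$ be a sincere Schur root with
$\lr{\bz,\bz}<0$, and put $\theta=\lr{-,\bz}$. There is a
$\theta$-stable dimension vector $e$ with $\lr{e,e}<0$.}

\mk\nd{\bf Proof.} We may work over $\mathbb C$. Define
$\az\in\mathbb ZI$ by $\lr{\az,-}=-\sigma_\bz$. Let $J_i$ be the
indecomposable injective at the vertex $i$. It has no nonzero map to
an indecomposable representation which is not injective. Therefore
$$\az_i=\lr{\az,\udim J_i}=\bz_i-\lr{\udim J_i,\bz}\geq\bz_i,$$
and $\az$ is a dimension vector. By (c),
$$\dim SI(l\az,n\theta)=\dim SI(n\bz,l\sigma_\bz).$$
By (a) and (b), for sufficiently divisible $l$ the right side is a
polynomial in $l$ of degree $1-n^2\lr{\bz,\bz}$. In particular $\az$
is $\theta$-semistable.

Suppose that the dimension vectors $e_j$ of its stable factors all
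satisfy $\lr{e_j,e_j}\geq0$. By (d), the left side is a polynomial in
$l$ of degree at most $\sum_j\dim SI(e_j,n\theta)$. The moduli space
of each $e_j$ has dimension at most one, so this sum is $O(n)$. For
large $n$ this is a contradiction. \eop

\mk\nd{\bf Theorem 5.2} {\sl Let $\bz$ be a Schur root with
$\lr{\bz,\bz}<0$, and let $N$ be given. For all large $n$, there are
$N$ elements of $\bB_{n\bz}$ with full support whose local systems
have ranks $r_1,\dots,r_N\geq N$, and whose joint monodromy group has
identity component $SO(r_1)\times\dots\times SO(r_N)$.}

\mk\nd{\bf Proof.} Replacing $Q$ by the support of $\bz$, we may
assume that $\bz$ is sincere. Take $e$ as in Lemma~5.1. For $1\leq
l\leq N$, let $c_l$ be the constant sheaf on $E_{2le}$. It is stable
by (b), it has $\varepsilon(c_l)=1$, and $D(c_l)=1-4l^2\lr{e,e}$ is
odd and at least $5$. Apply Theorem~4.2 with $e_0=2Ne$. \eop

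\mk\nd{\bf Corollary 5.3} {\sl A connected quiver without oriented
cycles is Dynkin or tame if and only if every element of its
canonical basis has a local system with finite monodromy.}

\mk\nd{\bf Proof.} The Dynkin and tame cases are contained in [L1],
[L3] and [LL]. A wild quiver has a Schur root of negative norm, by
[Ka], and Theorem~5.2 applies to it. \eop

\bigskip
\centerline{\bf 6. The stalks for a wild quiver}
\bigskip

\nd{\bf 6.1} We begin with a version in families of the construction
in [Re] and [H]. Let $S$ be an affine variety and $f:X\to S$ a
projective morphism.

\mk\nd{\bf Lemma 6.1} {\sl There are vector spaces $N_1,N_2$ and a
closed embedding
$$S\to\Hom(N_1,N_2)^m,\qquad s\mapsto(M_1(s),\dots,M_m(s)),$$
with the following property. Let $X'$ be the variety of triples
$(s,\ell_1,\ell_2)$, where $\ell_i\subseteq N_i$ are lines and
$M_j(s)\ell_1\subseteq\ell_2$ for all $j$. Then there is an
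$S$-morphism $X\to X'$ which is bijective on geometric points.}

\mk\nd{\bf Proof.} Realize $X$ in $\mathbb P^a\times S$ as the zero
set of finitely many forms $F_j$ of the same degree $d\geq1$, with
coefficients in $k[S]$. Let $R_d$ be the space of forms of degree $d$
in $x_0,\dots,x_a$. Put $N_1=R_d^*$ and $N_2=R_{d-1}^*\oplus k$. As
the $M_j(s)$ we take the maps
$$\partial_i:\lambda\mapsto(\lambda(x_i\,\cdot\,),0),\qquad
\lambda\mapsto(0,\lambda(F_j(s))),\qquad g(s)\partial_0,$$
where $g$ runs through a finite set of generators of $k[S]$. The last
family makes the map from $S$ a closed embedding.

For $\lambda\neq0$ the vectors $\partial_i\lambda$ are not all zero.
They span a line exactly when $\lambda$ vanishes on $xR_{d-1}$ for
all $x$ in some hyperplane of $R_1$. This means that $\lambda$ is
proportional to evaluation at a point $w\in\mathbb P^a$. The line
$\ell_2$ is then determined and lies in $R^*_{d-1}$. So the remaining
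conditions say that $F_j(s)(w)=0$ for all $j$. \eop

\mk\nd{\bf Lemma 6.2} {\sl Let $\lr{\bz,\bz}<0$, and let $e\leq\nu$ be
positive multiples of $\bz$. Let $\sigma$ be a linear form with
$\sigma(\bz)=0$, such that every dimension vector $u\leq\nu$ with
$\sigma(u)=0$ is proportional to $\bz$. Assume that the image of
$\pi:\widetilde E\to E_\nu$ meets the $\sigma$-semistable locus. Then
the intersection complex of this image, with constant coefficients,
is a sheaf $L_b$ with $b\in\bB_\nu$. On the $\sigma$-semistable locus
it is isomorphic to $R\pi_*\ql[\dim\widetilde E]$.}

\mk\nd{\bf Proof.} Let $y$ be $\sigma$-semistable, and let $A\neq A'$
be subrepresentations of dimension $e$. Both are $\sigma$-semistable,
and so is $A\cap A'$. Hence $u=\udim A/(A\cap A')$ is a positive
rational multiple of $\bz$.

The triples $(y,A,A')$ with a given $u$, and with no stability
condition, form a vector bundle over a $G_\nu$-orbit of pairs of
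subspaces. Put $w=\nu-e-u$. Counting the blocks which must vanish, we
find that this bundle has dimension
$$\dim E_\nu+\lr{e-u,2u+w}+2\lr{u,u+w}
=\dim\widetilde E+\lr{e-u,u}+\lr{u,\nu-e}.$$
This is less than $\dim\widetilde E$, since $\lr{\bz,\bz}<0$ and
$\nu-e\geq u$.

So, over the semistable locus, the complement of the diagonal in
$\widetilde E\times_{E_\nu}\widetilde E$ has dimension less than
$\dim\widetilde E$. Thus $\pi$ is small and generically injective
there, and $R\pi_*\ql[\dim\widetilde E]$ restricts to the intersection
complex of the image. By~1.2, the simple summand of
$R\pi_*\ql[\dim\widetilde E]$ which extends it belongs to the
canonical basis. \eop

\mk\nd{\bf 6.2} We can now prove the last result.

\mk\nd{\bf Theorem 6.3} {\sl Let $Q$ be a wild quiver without
oriented cycles. Let $f:X\to S$ be any projective morphism of
varieties, with $S$ affine. Then there are an element $b\in\bB_\nu$,
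a closed embedding $\iota:S\to E_\nu$ and an integer $d$ such that
$$\iota^*L_b\cong Rf_*\ql[d].$$
Moreover, $b$ can be chosen with trivial local system.}

\mk\nd{\bf Proof.} Take $N_1,N_2$ and $M_1,\dots,M_m$ from Lemma~6.1.
Choose a Schur root $\bz$ of negative norm. Replacing it by a
multiple, we may assume $-6\lr{\bz,\bz}\geq m$. Put
$$\nu=(2\dim N_1+3\dim N_2)\bz,\qquad e=5\bz.$$
By~5.1(a) and (b), there are $\sigma_\bz$-stable representations
$Y_1$ and $Y_2$ of dimensions $2\bz$ and $3\bz$. Perturb $\sigma_\bz$
slightly, among the forms vanishing on $\bz$, to a form $\sigma$ as
in Lemma~6.2. Then $Y_1$ and $Y_2$ are still $\sigma$-stable. Hence
$\Hom(Y_1,Y_2)=0$ and $\dim\Ext^1(Y_1,Y_2)=-6\lr{\bz,\bz}\geq m$.

Choose cocycles $\zeta_1,\dots,\zeta_m$ with linearly independent
classes in $\Ext^1(Y_1,Y_2)$. Let $\iota(s)$ be the extension
$$0\to Y_2\otimes N_2\to\iota(s)\to Y_1\otimes N_1\to0$$
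with cocycle $\sum_j\zeta_j\otimes M_j(s)$. This defines a closed
embedding $\iota:S\to E_\nu$ with image in the $\sigma$-semistable
locus.

A subrepresentation $A\subseteq\iota(s)$ of dimension $5\bz$ is
$\sigma$-semistable, and its stable factors are copies of $Y_1$ and
$Y_2$. The only solution of $2i+3j=5$ in non-negative integers is
$i=j=1$. So $A$ meets $Y_2\otimes N_2$ in $Y_2\otimes\ell_2$ and has
image $Y_1\otimes\ell_1$, for certain lines $\ell_i\subseteq N_i$.

Given two such lines, the possible $A$ correspond to the splittings
of the induced extension of $Y_1\otimes\ell_1$ by
$Y_2\otimes(N_2/\ell_2)$. Since the classes of the $\zeta_j$ are
independent, a splitting exists exactly when
$M_j(s)\ell_1\subseteq\ell_2$ for all $j$. It is then unique, and
$A=(Y_2\otimes\ell_2)\oplus(Y_1\otimes\ell_1)$ as a graded space.

By Lemma~6.1 we obtain an $S$-morphism
$X\to\widetilde E\times_{E_\nu}S$. It is proper and bijective on
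geometric points, hence a universal homeomorphism. Proper base change
gives $\iota^*R\pi_*\ql\cong Rf_*\ql$. The theorem now follows from
Lemma~6.2, with $d=\dim\widetilde E$. \eop

\mk\nd{\bf Remark.} By its definition, every $L_b$ is a shifted
summand of the direct image of a constant sheaf under a projective
morphism. So, for any one wild quiver, the summands of restrictions
of canonical basis sheaves to closed subvarieties are, up to shift,
exactly the summands of the complexes $Rf_*\ql$ above. Now take $S$
to be a point. An elliptic curve gives a stalk with cohomology in
both parities. A nodal cubic gives a stalk which is not pure. Thus
parity vanishing and pointwise purity fail for every wild quiver
without oriented cycles.

\end{document}
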